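\documentclass[12pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathcal{C}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\condN}{{\rm(N)}}

\title[Undecidability theorems]{Undecidability theorems for function fields of characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A classical theorem of R.~Robinson says that the rational function field $K(t)$ has an undecidable first-order theory if $K$ is formally real.
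The same is expected for every field $K$, and is known in positive characteristic.
The extensions of Robinson's theorem in characteristic zero need specific information on $K$, such as an embedding into a $p$-adic field or, in the work of Becher, Daans and Dittmann, largeness together with an extension of degree divisible by four.

We prove that $K(t)$ is undecidable for every field $K$ of characteristic zero that is not algebraically closed. The same holds for the function field of any curve over $K$ that has a closed point whose residue field is not algebraically closed.
\end{abstract}

\maketitle

\section{Introduction}

Throughout, $K$ is a field of characteristic zero and $F$ is a function field over $K$, that is, a finitely generated extension of transcendence degree one in which $K$ is algebraically closed.
We call $F$ \emph{undecidable} if no algorithm determines which sentences in the language of rings hold in $F$.
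Our point of departure is the following result.

\begin{theorem}[R.~Robinson 1964\footnote{See \cite{RRob}. The case of real closed $K$ is due to Malcev.}]\label{thm:Robinson}
If $K$ is formally real, then $K(t)$ is undecidable.
\end{theorem}

It is a long-standing problem whether every function field is undecidable, see the survey \cite{PZ}.
In positive characteristic this was proven by Eisentr\"ager and Shlapentokh \cite{ES09,ES17}.
In characteristic zero, the main results are of three kinds.
They all show that \emph{Hilbert's tenth problem} over $F$ is undecidable: for some finitely generated subring of $F$, no algorithm decides which systems of polynomial equations over that subring have a solution in $F$.

Firstly, one can exploit an ordering or a $p$-adic valuation on $K$.

\begin{theorem}[Denef, Kim--Roush, Moret-Bailly, Eisentr\"ager\footnote{See \cite{Denef,KR95} for $F=K(t)$ and \cite{MB,Eis07} for general $F$. For $p=2$ see \cite{DD}.}]\label{thm:padic}
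Assume that $F$ is formally real, or that $K$ is contained in a finite extension of $\QQ_p$ with $p$ odd.
Then Hilbert's tenth problem over $F$ is undecidable.
\end{theorem}

Secondly, $K$ can itself be a function field, as for $\mathbb{C}(t_1,t_2)$ and its finite extensions \cite{KR92,Eis04}.

Thirdly, and closest to the present work, one can assume that $K$ is \emph{large}, i.e.\ existentially closed in the Laurent series field $K(\!(S)\!)$.

\begin{theorem}[Becher--Daans--Dittmann 2023\footnote{See \cite{BDD}, where global fields $K$ and positive characteristic are also treated.}]\label{thm:BDD}
Assume that $K$ is large and has a finite extension of degree divisible by $4$.
Then the valuation rings of $F/K$ are existentially definable in $F$, and Hilbert's tenth problem over $F$ is undecidable.
\end{theorem}

These proofs have to produce zeros of given quadratic forms over $F$. They do so by means of a local-global principle or Tsen's theorem, and this is where the hypotheses on $K$ enter.
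We show that no such hypothesis is needed for the undecidability of $F$, as soon as there is a polynomial without a zero.

\begin{theorem}\label{thm:intro_main}
Let $F$ be a function field over $K$.
\begin{enumerate}
\item[$\condN$] Assume that $F/K$ has a place whose residue field is not algebraically closed.
\end{enumerate}
Then $F$ is undecidable.
More precisely, no recursive set of sentences true in $F$ contains all logically valid sentences.
\end{theorem}

Condition $\condN$ holds unless $K$ is algebraically closed, or $K$ is real closed and $F$ is not formally real (Remark \ref{rem:N}).
The problem for arbitrary function fields is thereby reduced to that for curves over algebraically closed fields, about which we prove nothing.
To our knowledge, Theorem \ref{thm:intro_main} is new already for $\QQ^{\rm ab}(t)$ and $\QQ^{\rm solv}(t)$, where $\QQ^{\rm ab}$ and $\QQ^{\rm solv}$ are the maximal abelian and the maximal prosolvable extension of $\QQ$.

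For rational function fields we obtain two sharper statements.

\begin{theorem}\label{thm:intro_arithmetic}
If $K$ is not algebraically closed, then $(\mathbb{N},+,\cdot)$ is interpretable with parameters in $K(t)$.
\end{theorem}

\begin{theorem}\label{thm:intro_large}
If $K$ is large and not algebraically closed, then the valuation ring $K[t]_{(t)}$ is existentially definable with parameters in $K(t)$, and Hilbert's tenth problem over $K(t)$ is undecidable.
\end{theorem}

For $F=K(t)$, the second of these removes the divisibility condition from the undecidability statement in Theorem \ref{thm:BDD}. It applies for instance to the union of the fields $\mathbb{C}(\!(S^{1/n})\!)$ with $3\nmid n$.

The method shares an ingredient with the approximation theorems of Anscombe, Dittmann and Fehm \cite[\S\S3--4]{ADF}.
They homogenise a polynomial that has no zero in any of the relevant residue fields.
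The resulting form computes minima of values at all these valuations at once, as in Roquette's work \cite{Roq}, and iterating it fuses any finite number of local solutions into a single element.
We use the first of these properties for the norm forms of the polynomials $Y^\ell-b$, with $b$ a variable.
Composing norms gives one element $h$ that is a value of any finite number of these forms and has prescribed behaviour at finitely many places.
Used as a parameter in a fixed formula, $h$ stores an unbounded amount of information.
Since $h$ is constructed as a norm, no local-global principle is required.
A pigeonhole argument then yields a uniform definition of finite sets of constants.

The use of norm forms to detect valuations goes back to J.~Robinson \cite{JRob} and Rumely \cite{Rum}, and uniformly definable finite sets are a classical route to undecidability \cite{RRob,Rum}.
Theorems \ref{thm:intro_arithmetic} and \ref{thm:intro_large} also rely on Denef's elliptic curve \cite{Denef}.

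Section \ref{sec:norms} contains what we need on norm forms, and Section \ref{sec:constants} prepares the field of constants.
The central result is Theorem \ref{thm:main}, proven in Section \ref{sec:main}.
In Section \ref{sec:applications} we derive the three theorems above and discuss the limits of the method.

\section{Norm forms}\label{sec:norms}

Let $\ell$ be a prime number and $E$ a field of characteristic zero containing a primitive $\ell$-th root of unity.
We write $E^{\times\ell}$ for the group of nonzero $\ell$-th powers.
For $b\in E^\times$ put $A_b=E[Y]/(Y^\ell-b)$ and
$$
 \phi_b(X_0,\dots,X_{\ell-1})={\rm N}_{A_b/E}\bigl(X_0+X_1Y+\dots+X_{\ell-1}Y^{\ell-1}\bigr).
$$
The coefficients of $\phi_b$ are polynomials in $b$ over $\ZZ$, and $\phi_b(X_0,-X_1,0,\dots,0)=X_0^\ell-bX_1^\ell$.
For $b,h\in E^\times$ we write
$$
 b\perp h\quad\text{if}\quad h=\phi_b(x_0,\dots,x_{\ell-1})\text{ for some }x_0,\dots,x_{\ell-1}\in E.
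$$
This relation is defined by an existential formula that depends only on $\ell$.
For fixed $b$, the elements $h$ with $b\perp h$ form a subgroup of $E^\times$ containing $E^{\times\ell}$.
It is all of $E^\times$ if $b\in E^{\times\ell}$, and otherwise it is the norm group of the cyclic extension $A_b=E(\sqrt[\ell]{b})$.

By a \emph{discrete valuation} we mean a surjective valuation $v\colon E^\times\to\ZZ$ that is trivial on $\QQ$.
Its residue field is denoted by $Ev$, and residues by a bar.

\begin{lemma}\label{lem:local}
Let $v$ be a discrete valuation on $E$ and let $b\perp h$.
\begin{enumerate}
\item If $v(b)=0$ and $\ell\nmid v(h)$, then $\bar b\in(Ev)^{\times\ell}$.
\item If $v(h)=0$ and $\ell\nmid v(b)$, then $\bar h\in(Ev)^{\times\ell}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), suppose that $Y^\ell-\bar b$ has no zero in $Ev$.
Then it is irreducible, so $\phi_{\bar b}$ is the norm form of a field extension and has only the trivial zero.
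Dividing by a coordinate of least value, we obtain
$$
 v(\phi_b(x_0,\dots,x_{\ell-1}))=\ell\cdot\min_i v(x_i)
$$
for every nonzero tuple. Hence $\ell\mid v(h)$, a contradiction.

In (2), $A_b$ is a field in which $v$ is totally ramified, so the unique extension of $v$ to $A_b$ has residue field $Ev$.
If $h={\rm N}_{A_b/E}(z)$, then $z$ is a unit, and all its conjugates have the same residue $\bar z$.
Thus $\bar h=\bar z^{\ell}$.
\end{proof}

\begin{lemma}\label{lem:transfer}
Let $E'/E$ be a finite extension of degree $n$ prime to $\ell$, and let $b,h\in E^\times$.
Then $b\perp h$ holds in $E'$ if and only if it holds in $E$.
\end{lemma}

\begin{proof}
Suppose that $h$ is the norm of $z\in A_b\otimes_EE'$.
By transitivity of norms, $h^n={\rm N}_{E'/E}(h)$ is the norm to $E$ of ${\rm N}_{A_b\otimes E'/A_b}(z)\in A_b$.
So $b\perp h^n$ and $b\perp h^\ell$ hold in $E$, and hence so does $b\perp h$.
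The converse is trivial.
\end{proof}

The next statement is the approximation theorem on which the rest of the paper is built.
Its point is that $n$ and $m$ are arbitrary while there is only one $h$.

\begin{proposition}\label{prop:approx}
Let $v_1,\dots,v_m$ be distinct discrete valuations on $E$, and let $b_1,\dots,b_n$ and $h_1,\dots,h_m$ be elements of $E^\times$.
Assume that for all $i$ and $j$ we have $v_j(b_i)=0$, and that the residue of $b_i$ is an $\ell$-th power in $Ev_j$.
Then there exists $h\in E^\times$ with
$$
 b_i\perp h\ \text{ for }i=1,\dots,n\qquad\text{and}\qquad v_j(h/h_j-1)>0\ \text{ for }j=1,\dots,m.
$$
\end{proposition}

\begin{proof}
Let $L=E(\sqrt[\ell]{b_1},\dots,\sqrt[\ell]{b_n})$, and let $E_j$ be the completion of $E$ at $v_j$, with maximal ideal $\mathfrak{m}_j$.
By Hensel's lemma every $b_i$ is an $\ell$-th power in $E_j$, so $v_j$ splits completely in $L$.
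Its extensions to $L$ therefore correspond to the $[L:E]$ embeddings $\sigma\colon L\to E_j$ over $E$, and ${\rm N}_{L/E}(z)=\prod_\sigma\sigma(z)$ for $z\in L$.

By the Artin--Whaples approximation theorem there is $z\in L^\times$ such that, for each $j$, one of these embeddings maps $z$ into $h_j(1+\mathfrak{m}_j)$ and all the others map it into $1+\mathfrak{m}_j$.
Then $h={\rm N}_{L/E}(z)$ lies in $h_j(1+\mathfrak{m}_j)$ for each $j$.
Moreover, $h$ is a norm from each of the intermediate fields $E(\sqrt[\ell]{b_i})$.
\end{proof}

\section{A condition on the field of constants}\label{sec:constants}

We will work with the following form of condition $\condN$, which concerns the field $K$ and a prime number $\ell$.

\begin{assumption}\label{ass}
The field $K$ contains a primitive $\ell$-th root of unity and an element $a\in K^\times\setminus K^{\times\ell}$.
\end{assumption}

\begin{lemma}\label{lem:reduction}
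\begin{enumerate}
\item If $K$ is not algebraically closed, then some finite extension $K'$ of $K$ satisfies Assumption \ref{ass} for some $\ell$.
\item If $F/K$ satisfies $\condN$, then $K'$ can be chosen such that $F'=FK'$ contains a nonconstant $t$ with $[F':K'(t)]$ prime to $\ell$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), take a nontrivial finite Galois extension $L/K$ and a subgroup of prime order $\ell$ of its Galois group, with fixed field $K_0$.
Let $K'$ arise from $K_0$ by adjoining the $\ell$-th roots of unity.
As $[K':K_0]$ divides $\ell-1$, the extension $LK'/K'$ is cyclic of degree $\ell$, and Kummer theory provides $a$.

For (2), apply (1) to the residue field of a place as in $\condN$.
Then $F'/K'$ has a place $P$ of degree one.
By the Riemann--Roch theorem, for every sufficiently large $n$ there is $t\in F'$ with pole divisor $nP$, so that $[F':K'(t)]=n$.
Choose $n$ prime to $\ell$.
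\end{proof}

\begin{remark}\label{rem:N}
If $K$ is neither algebraically closed nor real closed, then by the Artin--Schreier theorem no finite extension of $K$ is algebraically closed, so $\condN$ holds.
If $K$ is real closed, then $\condN$ says that $F/K$ has a place of degree one. By the Artin--Lang theorem, this is the case exactly when $F$ is formally real.
\end{remark}

We also need an infinite definable set of constants.
The use of curves of positive genus for this purpose is standard, cf.~\cite{Koe}.
For odd $n\geq1$ let $\EE_n$ be the elliptic curve $y^2=x^3+nx+1$ over $\QQ$.

\begin{lemma}\label{lem:constants}
The point $(0,1)$ of $\EE_n$ has infinite order.
For some odd $n$, the set
$$
 \CC_n=\{x\in F:\ x^3+nx+1\text{ is a square in }F\}
$$
is an infinite subset of $K$.
If $F=K(t)$, then $n=1$ has this property.
\end{lemma}

\begin{proof}
The double of $(0,1)$ has abscissa $n^2/4\notin\ZZ$, so it is not a torsion point by the Nagell--Lutz theorem. In particular $\CC_n$ is infinite.

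An element of $\CC_n\setminus K$ gives a nonconstant morphism from the curve of $F/K$ to $\EE_n$.
In that case $\EE_n$ is isogenous over $\overline K$ to a factor of the Jacobian of this curve, which is impossible if $F=K(t)$.
The Jacobian has only finitely many simple factors up to isogeny, so it remains to see that the $\EE_n$ lie in infinitely many geometric isogeny classes.

We have $j(\EE_n)=6912n^3/(4n^3+27)$.
For every prime $p>3$ with $p\equiv2\pmod3$ there is an odd $n$ with $p\mid4n^3+27$, and then $\EE_n$ does not have potentially good reduction at $p$.
The set of primes with this last property is finite for each curve and depends only on the geometric isogeny class \cite[VII.5.5, VII.7.2]{Sil}.
\end{proof}

\section{The definability theorem}\label{sec:main}

In this section $K$, $\ell$ and $a$ are as in Assumption \ref{ass}.
In the three lemmas below, $\perp$ refers to the field $K(t)$.
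For $c\in K$ let $v_c$ be the discrete valuation on $K(t)$ that is trivial on $K$ and has $v_c(t-c)=1$.
For $h\in K(t)^\times$ let $Z(h)\subseteq\overline K$ be the finite set of zeros and poles of $h$ on the affine line.
Given in addition a nonconstant $g\in K[t]$, we put
$$
 X(g,h)=\Bigl\{x\in K:\ \frac{g-x}{t-x}\perp h\Bigr\},\qquad
 Y(g,h)=\{x\in K:\ g-x\perp h\}.
$$

We first show that the sets $X(g,h)$ separate finite sets. They do so in such a way that the values of $h$ on the prescribed set differ from almost all its other values on $X(g,h)$.

\begin{lemma}\label{lem:X}
Let $C,D\subseteq K$ be disjoint finite sets. There exist $g$ and $h$ such that
\begin{enumerate}
\item $C\subseteq X(g,h)$ and $D\cap X(g,h)=\emptyset$,
\item $h(c)=a$ for all $c\in C$, and
\item $h(x)\in K^{\times\ell}$ for all but finitely many $x\in X(g,h)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Hermite interpolation there is $g\in K[t]$ of degree at least $2$ with
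$$
 g(x)=x\ \text{ for }x\in C\cup D,\qquad g'(c)=1\ \text{ for }c\in C,\qquad g'(d)=a\ \text{ for }d\in D.
$$
Write $b_x=(g-x)/(t-x)$ for $x\in K$.
If $x\in C\cup D$, then $b_x$ is a polynomial with $b_x(x)=g'(x)$ and $b_x(y)=1$ for all other $y\in C\cup D$.
In particular, for $c\in C$ the polynomial $b_c$ takes the value $1$ on all of $C\cup D$.
Proposition \ref{prop:approx} thus gives $h\in K(t)^\times$ with
$$
 b_c\perp h\ \text{ and }\ h(c)=a\quad\text{for }c\in C,\qquad v_d(h)=1\quad\text{for }d\in D.
$$
For $d\in D$ we have $b_d(d)=a\notin K^{\times\ell}$, so $d\notin X(g,h)$ by Lemma \ref{lem:local}(1).
This proves (1) and (2).

All but finitely many $x\in K$ satisfy $g(x)\neq x$ and $x\notin Z(h)$.
For these we have $v_x(b_x)=-1$ and $v_x(h)=0$, so (3) follows from Lemma \ref{lem:local}(2).
\end{proof}

Let $Z\subseteq\overline K$ be finite. For $x,x'\in K\setminus Z$ we write $x\sim_Zx'$ if
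$$
 \frac{x'-\alpha}{x-\alpha}\in K(\alpha)^{\times\ell}\quad\text{for all }\alpha\in Z.
$$
This is an equivalence relation, which in general has infinitely many classes.
The sets $Y(g,h)$ serve to cut their number down.

\begin{lemma}\label{lem:Y}
Let $Z\subseteq\overline K$ and $C\subseteq K\setminus Z$ be finite.
There exist $g$ and $h$ such that $C\subseteq Y(g,h)$ and $Y(g,h)\setminus Z$ meets only finitely many classes of $\sim_Z$.
\end{lemma}

\begin{proof}
Write $Z=\{\alpha_1,\dots,\alpha_m\}$.
Let $M=K(\xi)$ be a finite extension that contains $Z$ and an $\ell$-th root of $\alpha_j-c$ for each $j$ and each $c\in C$.
The minimal polynomials $p_j$ of the elements $\xi+j$ over $K$ are pairwise distinct, since these elements have distinct traces.
Let $w_j$ be the $p_j$-adic valuation on $K(t)$, and identify its residue field with $M$ via $t\mapsto\xi+j$.

By the Chinese remainder theorem there is a nonconstant $g\in K[t]$ with $g(\xi+j)=\alpha_j$ for all $j$.
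For $c\in C$, the residue of $g-c$ at $w_j$ is $\alpha_j-c\in M^{\times\ell}$.
Proposition \ref{prop:approx} therefore gives $h$ with $g-c\perp h$ for all $c\in C$ and $w_j(h)=1$ for all $j$.

Now let $x\in Y(g,h)\setminus Z$.
Lemma \ref{lem:local}(1), applied to $w_j$, shows that
$$
 \alpha_j-x\in K(\alpha_j)^\times\cap M^{\times\ell}.
$$
By Kummer theory this group is finite modulo $K(\alpha_j)^{\times\ell}$, because $M/K(\alpha_j)$ is finite.
Hence there are only finitely many possibilities for the class of $x$.
\end{proof}

The third lemma is the only place where we represent a \emph{given} element by a norm form.
It is a special case of Faddeev's description of the Brauer group of $K(t)$, see \cite[\S6.4]{GS}, but an explicit identity suffices.

\begin{lemma}\label{lem:neighbours}
Let $h\in K(t)^\times$ and $Z=Z(h)$, and let $x,x'\in K\setminus Z$ be distinct.
If $x\sim_Zx'$ and $h(x)\in K^{\times\ell}$, then
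$$
 \frac{t-x'}{t-x}\perp h.
$$
\end{lemma}

\begin{proof}
Put $u=(t-x')/(t-x)$ and $L=K(t)(y)$, where $y^\ell=u$.
The element $h/h(x)$ is a product of integer powers of polynomials $p/p(x)$, where $p$ is the minimal polynomial over $K$ of some $\alpha\in Z$.
As $h(x)\in K^{\times\ell}$, it suffices to show that each $p/p(x)$ is a norm from $L$.

Let $M=K(\alpha)$, and choose $\eta\in M$ with $\eta^\ell=u(\alpha)$, which is possible since $x\sim_Zx'$.
The extension $LM/M(t)$ has degree $\ell$, as $u$ has a simple zero.
From $1-u=(x'-x)/(t-x)$ we get
$$
 {\rm N}_{LM/M(t)}\Bigl(\frac{\eta-y}{1-y}\Bigr)
 =\frac{u(\alpha)-u}{1-u}
 =1-\frac{1-u(\alpha)}{1-u}
 =1-\frac{t-x}{\alpha-x}
 =\frac{t-\alpha}{x-\alpha}.
$$
Taking the norm from $M(t)$ to $K(t)$ shows that $p/p(x)$ is a norm from $LM$, and hence from $L$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $F$ be a finite extension of $K(t)$ and let $\CC\subseteq K$.
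\begin{enumerate}
\item[\rm(K)] Assume that $K$ and $\ell$ satisfy Assumption \ref{ass}.
\item[\rm(D)] Assume that the degree $[F:K(t)]$ is prime to $\ell$.
\item[\rm(C)] Assume that $\CC$ is definable in $F$.
\end{enumerate}
Then there are formulas $\delta(x;\underline p)$ and $\varepsilon(x,y;\underline p)$ in the language of rings with the following property.
For every finite $C\subseteq\CC$ and every $R\subseteq C\times C$ there is a tuple $\underline p$ from $F$ with
$$
 C=\{x\in F:F\models\delta(x;\underline p)\}\quad\text{and}\quad R=\{(x,y)\in F^2:F\models\varepsilon(x,y;\underline p)\}.
$$
\end{theorem}

\begin{proof}
We will apply $\perp$ only to elements of $K(t)$.
By Lemma \ref{lem:transfer} it does not matter whether we evaluate it in $K(t)$ or in $F$.

Let $C\subseteq\CC$ be finite.
Choose $g_1,h_1$ by Lemma \ref{lem:X} for the sets $C$ and $D=\emptyset$.
The set $Z=Z(h_1)$ is disjoint from $C$, since $h_1$ takes the value $a$ on $C$.
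Choose $g_2,h_2$ by Lemma \ref{lem:Y} for $Z$ and $C$.
Let $J$ be the set of those
$$
 x\in\CC\cap X(g_1,h_1)\cap Y(g_2,h_2)
$$
for which there is \emph{no} $x'\in\CC\setminus\{x\}$ with $(t-x')/(t-x)\perp h_1$.

We have $C\subseteq J$.
Indeed, let $c\in C$ and $x'\in\CC\setminus\{c\}$.
Then $(t-x')/(t-c)$ has value $-1$ at $v_c$, while $h_1(c)=a\notin K^{\times\ell}$.
So Lemma \ref{lem:local}(2) rules out $(t-x')/(t-c)\perp h_1$.

Moreover, $J$ is finite.
Otherwise, by Lemma \ref{lem:X}(3), infinitely many $x\in J\setminus Z$ satisfy $h_1(x)\in K^{\times\ell}$.
As they lie in $Y(g_2,h_2)$, two distinct ones among them, say $x$ and $x'$, satisfy $x\sim_Zx'$.
Lemma \ref{lem:neighbours} then gives $(t-x')/(t-x)\perp h_1$, contradicting $x\in J$.

We can therefore apply Lemma \ref{lem:X} to $C$ and $D=J\setminus C$, and obtain $g_3,h_3$ with
$$
 C=J\cap X(g_3,h_3).
$$
The right-hand side is defined in $F$ by a formula $\delta$ that does not depend on $C$. Its parameters are $t$, the $g_i$ and $h_i$, and those occurring in the definition of $\CC$.

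Finally, let $R\subseteq C\times C$.
Choose $\gamma\in\QQ$ such that $\iota(x,y)=x+\gamma y$ is injective on $C\times C$.
Lemma \ref{lem:X}, applied to $\iota(R)$ and $\iota((C\times C)\setminus R)$, gives $g_4,h_4$ with
$$
 R=\{(x,y)\in C\times C:\ x+\gamma y\in X(g_4,h_4)\}.
$$
This provides $\varepsilon$, after adding $\gamma,g_4,h_4$ to the parameters.
\end{proof}

\begin{remark}
The theorem makes no claim about the sets defined by other choices of $\underline p$, and these may well be infinite.
The applications below are arranged so that this does no harm.
\end{remark}

\section{Applications and limitations}\label{sec:applications}

\subsection{Undecidability}

We use Trakhtenbrot's theorem in the following form, see \cite{Tra} and \cite[Chapters 2 and 3]{BGG}.
In the language with one binary relation symbol, there is no recursive set of sentences that contains all logically valid sentences and contains no sentence that fails in some finite structure.

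\begin{proof}[Proof of Theorem \ref{thm:intro_main}]
Let $K'$, $F'$, $\ell$ and $t$ be as in Lemma \ref{lem:reduction}(2).
By Lemma \ref{lem:constants} there is an infinite subset of $K'$ that is definable in $F'$, and we apply Theorem \ref{thm:main} to it.

Identify $F'$ with $F^d$ by means of a basis, and treat the structure constants of the multiplication as further parameters.
This turns $\delta$ and $\varepsilon$ into formulas $\delta'(\underline x;\underline q)$ and $\varepsilon'(\underline x,\underline y;\underline q)$, where $\underline x$ and $\underline y$ are $d$-tuples.
Every finite set with a binary relation is isomorphic to the structure defined in $F$ by $\delta'$ and $\varepsilon'$ for some $\underline q$.

For a sentence $\sigma$ about one binary relation, let $\sigma^*$ be the sentence in the language of rings which says the following: for all $\underline q$ for which $\delta'$ defines a nonempty set, this set satisfies $\sigma$ when equipped with the restriction of the relation defined by $\varepsilon'$.
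The map $\sigma\mapsto\sigma^*$ is computable.
If $\sigma$ is logically valid, then so is $\sigma^*$.
If $\sigma$ fails in a finite structure, then $\sigma^*$ fails in $F$.

Hence, if $T$ were a recursive set of sentences true in $F$ that contains all logically valid ones, then $\{\sigma:\sigma^*\in T\}$ would contradict Trakhtenbrot's theorem.
\end{proof}

\begin{corollary}
Let $L$ be a finitely generated transcendental extension of an arbitrary field.
If $L$ is decidable, then $L(\sqrt{-1})$ is a decidable function field in one variable over an algebraically closed field of characteristic zero.
\end{corollary}

\begin{proof}
Positive characteristic is excluded by \cite{ES17}.
Write $L$ as a function field in one variable over a subfield $K$ that is algebraically closed in $L$.
By Theorem \ref{thm:intro_main} and Remark \ref{rem:N}, the field $K(\sqrt{-1})$ is algebraically closed.
Finally, $L(\sqrt{-1})$ is interpretable in $L$ without parameters.
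\end{proof}

\subsection{Interpreting arithmetic}

Let $f=X^3+X+1$, so that $\EE_1$ is the curve $y^2=f(x)$.
It has no complex multiplication, as $j(\EE_1)=6912/31$ is not integral.
Let $\EE$ be the elliptic curve $f(t)y^2=f(x)$ over $K(t)$, and let $P=(t,1)$.
Denef \cite[\S3]{Denef} proved the following, for every field $K$ of characteristic zero.
\begin{enumerate}
\item[(a)] The point $P$ has infinite order and generates $\EE(K(t))$ modulo its $2$-torsion.
\item[(b)] For $n\neq0$, the function $x(nP)/(t\,y(nP))$ takes the value $n$ at $t=\infty$.
\end{enumerate}
By (a), $\Gamma=2\EE(K(t))$ is an existentially definable infinite cyclic group, generated by $Q=2P$.

\begin{proof}[Proof of Theorem \ref{thm:intro_arithmetic}]
Finite extensions of $K(t)$ are interpretable in $K(t)$, so by Lemma \ref{lem:reduction}(1) we may suppose that Assumption \ref{ass} holds.
We identify $\Gamma$ with $\ZZ$ via $n\mapsto nQ$, and have to define multiplication on it.

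At $t=0$, the curve $\EE$ reduces to $\EE_1$, and $P$ reduces to the point $(0,1)$ of infinite order.
So for $n\neq0$ the function $x(nQ)$ has a finite value $c_n\in\CC_1$ at $0$, and $c_n=c_m$ if and only if $n=\pm m$.
For $n\neq0$ and $c\in K$ put
$$
 b_{n,c}=1+\frac{(x(nQ)-c)^\ell}{t}.
$$
Then $b_{n,c}(0)=1$ if $c=c_n$, and $v_0(b_{n,c})=-1$ otherwise.

Let $A\subseteq\ZZ\setminus\{0\}$ be finite with $A=-A$, and let $C=\{c_n:n\in A\}$.
By Proposition \ref{prop:approx} there is $h$ with $h(0)=a$ and $b_{n,c_n}\perp h$ for all $n\in A$.
By Lemma \ref{lem:local}(2), $b_{n,c}\perp h$ is possible only if $c=c_n$.
Therefore
$$
 A=\{n\neq0:\ b_{n,c}\perp h\text{ for some }c\in C\}.
$$
Theorem \ref{thm:main}, with $\CC=\CC_1$, defines $C$ by a fixed formula.
So there is a family $\mathcal{F}$ of subsets of $\ZZ$, defined by one formula with varying parameters, that includes every finite symmetric set containing $0$.

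The interval $I_n=\{m:|m|\leq|n|\}$ is the smallest subset of $\ZZ$ that contains $0$ and contains $j\pm1$ whenever it contains $j\notin\{n,-n\}$.
As $I_n\in\mathcal{F}$, it is the intersection of all members of $\mathcal{F}$ with this property.
Thus the relation $|m|\leq|n|$ is definable, and so is $\mathbb{N}=\{m:|m|\leq|m+1|\}$.

Likewise, $I_n\cap m\ZZ\in\mathcal{F}$ is the smallest set that contains $0$ and, with every $j$, those of $j\pm m$ that lie in $I_n$.
Hence divisibility is definable.
By a theorem of J.~Robinson \cite{JRob}, multiplication of positive integers is definable from addition and divisibility.
\end{proof}

\subsection{Large fields}

Over a large field, the element $x'$ in Lemma \ref{lem:neighbours} always exists, and no negation is needed.
The use of largeness to obtain constants that behave like infinitesimals follows \cite{BDD}.

\begin{proposition}\label{prop:large}
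Let $K$ be a large field satisfying Assumption \ref{ass}, and let $z\in K(t)$.
Then $v_0(z)\geq0$ if and only if there exists $s\in\CC_1\setminus\{0\}$ with
$$
 \frac{t-s^\ell}{t}\perp1+atz^\ell.
$$
\end{proposition}

\begin{proof}
Put $h=1+atz^\ell$.
Suppose first that $v_0(z)\geq0$, so that $h(0)=1$.
Consider the conditions
$$
 s\neq0,\qquad r^2=f(s),\qquad 0\neq\eta_\alpha^\ell=1-s^\ell/\alpha\quad\text{for }\alpha\in Z(h)
$$
on $s,r\in K$ and $\eta_\alpha\in K(\alpha)$.
After choosing bases of the fields $K(\alpha)$, they form a quantifier-free condition over $K$ on finitely many unknowns.
By Hensel's lemma it is satisfied in $K(\!(S)\!)$ with $s=S$, and hence it is satisfied in $K$.
For such a solution we have $s\in\CC_1\setminus\{0\}$, $s^\ell\notin Z(h)$ and $0\sim_{Z(h)}s^\ell$.
So Lemma \ref{lem:neighbours} applies with $x=0$ and $x'=s^\ell$.

Now suppose that $v_0(z)<0$ and that $b=(t-s^\ell)/t$ satisfies $b\perp h$ for some $s\in K^\times$.
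Since $s^\ell/t=1-b$ is a value of $\phi_b$, we have $b\perp t$, and therefore
$$
 b\perp\frac{h}{tz^\ell}=a+\frac{1}{tz^\ell}.
$$
The right-hand side takes the value $a$ at $0$, whereas $v_0(b)=-1$.
This contradicts Lemma \ref{lem:local}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:intro_large}]
Let $K'$ be as in Lemma \ref{lem:reduction}(1). It is large by \cite[Proposition 1.2]{Pop}.
Proposition \ref{prop:large} gives an existential definition of $K'[t]_{(t)}$ in $K'(t)$.
Writing it out in a basis of $K'/K$, we get one of $K[t]_{(t)}=K'[t]_{(t)}\cap K(t)$ in $K(t)$.

The rest is Denef's argument.
By the automorphism $t\mapsto1/t$, the valuation ring at $t=\infty$ is existentially definable, and hence so is its maximal ideal $\mathfrak{m}_\infty$.
By (b), the existentially definable set
$$
 \mathcal{D}=\{0\}\cup\Bigl\{\frac{x(\gamma)}{2t\,y(\gamma)}:\ \gamma\in\Gamma\setminus\{0\}\Bigr\}
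$$
consists of functions regular at $\infty$, and the set of their values there is $\ZZ$.
So a polynomial $q$ over $\ZZ$ has an integer zero if and only if $q(d_1,\dots,d_k)\in\mathfrak{m}_\infty$ for some $d_1,\dots,d_k\in\mathcal{D}$.
The claim now follows from the undecidability of Hilbert's tenth problem over $\ZZ$.
\end{proof}

\subsection{The $\condN$ condition}

If $K$ is algebraically closed, then by Tsen's theorem $b\perp h$ holds for all nonzero $b$ and $h$ in every function field over $K$.
Our formulas then carry no information, so the method cannot reach $\mathbb{C}(t)$.

For fields $K$ that are not large, the definition of the set $J$ in the proof of Theorem \ref{thm:main} involves the negation of an existential formula.
We therefore obtain the undecidability of the full theory of $F$, but we do not obtain the undecidability of Hilbert's tenth problem under $\condN$ alone.

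\end{document}
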